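\documentclass[11pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\numberwithin{algorithm}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Hist}{\mathcal{H}}
\newcommand{\Err}{\mathcal{E}}

\begin{document}

\title{Online Monotone Submodular Allocation against the Optimal Online Policy\\ --- Continuous Greedy Algorithm on Scenario Tree ---}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the online allocation of indivisible items to agents with random monotone submodular valuations. The benchmark is the best online policy with unlimited computation.
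For independent valuations, we give a polynomial-time policy with approximation factor $1-1/e-\epsilon$.
The constant $1-1/e$ is optimal under value oracles, and the best earlier factor known to us is $1/2+\Omega(1)$.
For bounded valuations with arbitrary correlations, we reach the same factor in quasi-polynomial time, up to an inverse-polynomial additive error.
Online policies form a distributive lattice. We relax this lattice to flows on the \emph{scenario tree} and run a continuous greedy algorithm on the multilinear extension.
The tree is exponentially large, but the motion is steered by prices that obey a conservation law, and so it can be computed along the realized branch by nested simulation of small depth.
\end{abstract}

\tableofcontents
\clearpage

\section{Introduction}

\subsection{Problem and Result}

This paper deals with Bayesian online allocation under submodular valuations.

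There are $m$ items and $T$ agents.
Agent $t$ has a \emph{type} $\theta_t$ from a finite set.
The type determines a \emph{valuation} $v_t=v_{t,\theta_t}\colon 2^{[m]}\to\R_+$, which is monotone, submodular, and zero on the empty set.
Valuations are accessed through a value oracle.
The vector $(\theta_1,\dots,\theta_T)$ is drawn from a known prior, and the agents arrive in the order $1,\dots,T$.
An \emph{online policy} observes $\theta_t$ and then irrevocably gives agent $t$ a set $S_t$ of unassigned items.
The problem is
\begin{align}
\label{eq:problem}
\begin{array}{ll}
\text{maximize} & \E\bigl[\sum_{t=1}^T v_t(S_t)\bigr]\\[2pt]
\text{subject to} & S_1,\dots,S_T \text{ are pairwise disjoint},\\
& S_t \text{ depends on the types only through } \theta_1,\dots,\theta_t .
\end{array}
\end{align}
The objective is called the \emph{welfare}, and $\OPT$ denotes its optimal value.
An efficient policy that approximates $\OPT$ is said to give a \emph{philosopher inequality}.

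Our main result determines the best constant in such an inequality.

\begin{theorem}
\label{thm:main}
Suppose that the types are independent and that their distributions are listed explicitly.
For every fixed $\epsilon>0$, there is a randomized polynomial-time online policy whose welfare is at least $(1-1/e-\epsilon)\OPT$.
\end{theorem}

The running time is $(n/\epsilon)^{O(\epsilon^{-12})}$ for input size $n$; we have not tried to reduce the exponent.
If every type is deterministic, then \eqref{eq:problem} is the offline submodular welfare problem.
For that problem, any constant factor above $1-1/e$ requires exponentially many value queries~\cite{MSV08}, and is NP-hard for explicitly given valuations~\cite{KLMM08}.
Hence the constant in Theorem~\ref{thm:main} cannot be raised.

The method also works without independence.
A \emph{conditional sampler} takes $(\theta_1,\dots,\theta_t)$ and draws $(\theta_{t+1},\dots,\theta_T)$ from the conditional distribution.

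\begin{theorem}
\label{thm:correlated}
Suppose that the prior is arbitrary and is given by a conditional sampler, and that $v_t([m])\le 1$ always holds.
For all $\epsilon,\zeta\in(0,1)$, there is a randomized online policy whose welfare is at least $(1-1/e-\epsilon)\OPT-\zeta$.
It uses $\exp(\mathrm{poly}(1/\epsilon,\log(mT/\zeta)))$ steps, including sampler and oracle calls.
\end{theorem}

In particular, if $\OPT$ is at least inverse-polynomial in $mT$, we obtain the factor $1-1/e-\epsilon$ in quasi-polynomial time.

\begin{example}
An operator leases $m$ sensors to clients who arrive over a season.
Each client has a region of interest, and values a set of sensors by the area that they cover in this region.
This is a monotone submodular valuation.
If the regions are drawn independently from known lists, Theorem~\ref{thm:main} applies.
If they all follow a common weather process that the operator can simulate, Theorem~\ref{thm:correlated} applies.
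\end{example}

\subsection{Background and Motivation}

The classical benchmark for \eqref{eq:problem} is the \emph{prophet}, who sees all the types in advance.
For independent types, Feldman, Gravin, and Lucier~\cite{FGL15} obtained half of the prophet's welfare for XOS valuations, which include the submodular ones.
The factor $1/2$ is tight even for one item.
For correlated types, no constant fraction of the prophet's welfare is attainable~\cite{HK83}.
These limits come from a lack of information, so they do not tell us how well $\OPT$ can be approximated.

Papadimitriou, Pollner, Saberi, and Wajc~\cite{PPSW24} studied this computational question for unit-demand agents, that is, for online matching.
They proved that approximating $\OPT$ within some constant less than one is PSPACE-hard, and they gave a $0.51$-approximation.
Later improvements include $1-1/e$~\cite{BDM22}, $0.652$~\cite{NSW25}, and $0.678$~\cite{BDPSW25}.
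Braun, Kesselheim, Pollner, and Saberi~\cite{BKPS24} exceeded $1/2$ for agents who take several items up to a capacity.
For submodular valuations, Sun, Tang, and Wang~\cite{STW26} obtained $1/2+\Omega(1)$ by rounding an online configuration LP.
This is the closest earlier work, and the best bound of which we are aware.

The LPs in these works average over the history.
When such an LP is rounded, the availabilities of different items become correlated through the types of the earlier agents, and controlling this correlation is the main difficulty.
In the offline problem there is no such difficulty: the continuous greedy algorithm, followed by independent rounding of the items, achieves $1-1/e$~\cite{Vondrak08,CCPV11}.
This leaves the following question.

\begin{problem}
Can the optimal online policy for submodular agents be approximated as well as the optimal offline allocation?
\end{problem}

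Under value oracles, Theorem~\ref{thm:main} answers it affirmatively.

\subsection{Proof Outline}

Our approach resembles the way in which Maehara, Nakashima, and Yamaguchi~\cite{MNY19} carried the continuous greedy algorithm to distributive lattices.
They relax the lattice to a continuous space, assemble a multilinear extension from local pieces, and move along curves whose velocity is a conserved flow on the underlying poset.
Conservation lets them compare marginal gains at different places of the poset, and this restores the concavity that the greedy analysis needs.

Online policies also form a distributive lattice, whose poset consists of $m$ copies of the scenario tree.
The theorem of \cite{MNY19} does not apply to it, because the poset is exponentially large and the welfare need not be DR-submodular on it.
We use a different relaxation and a different motion.

First, we relax a policy to a flow of each item down the tree, and we add up the multilinear extensions at the nodes (Section~\ref{sec:extension}).
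The flow may depend on the whole history.
Once the types are fixed, the items can be rounded independently and online, with no loss (Lemma~\ref{lem:rounding}).

Second, we increase the flow in $K$ greedy phases (Section~\ref{sec:greedy}).
There is one capacity constraint for each item and each branch, and we give it a multiplier.
The \emph{price} at a node is the average of the multipliers over the branches through that node.
Thus the probability-weighted price is itself a conserved flow, and this lets us compare marginal gains at different nodes (Lemma~\ref{lem:conservation}).
The result is a $1-1/e$ guarantee with a correction term that depends on the multipliers (Theorem~\ref{thm:greedy}).
A price in phase $l$ can be estimated by simulating the first $l-1$ phases on sampled futures, so the running time is exponential only in $K$.

Third, we choose the multipliers so that the correction term pays for all violations of capacity while $K$ stays small.
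For independent types, we first reserve an $\epsilon$-fraction of each item for a preliminary allocation.
After it, the largest remaining marginal values of the items sum to $O(\OPT/\epsilon^2)$, and a constant $K$ suffices (Section~\ref{sec:independent}).
For correlated types, multiplicative updates give a polylogarithmic $K$ (Section~\ref{sec:correlated}).

\subsection{Other Related Work}

Several of our tools are known.
Prices that are conditional expectations of pathwise multipliers are classical in stochastic programming~\cite{RW76}.
Nested simulation of bounded depth was used by Chen and Goldberg~\cite{CG18} for optimal stopping, and by Cetin, Chen, and Goldberg~\cite{CCG25} for online packing LPs with general correlations.
The latter work runs a gradient method implicitly on the scenario tree, as we do, for linear objectives and with additive error.

We update coordinates one at a time as in \cite{BV14}, and we weight the phases as in Feldman's algorithm for the sum of a submodular function and a linear function~\cite{Feldman21}.
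The multipliers follow online gradient ascent~\cite{Zinkevich03} or multiplicative weights.
The latter was combined with the continuous greedy algorithm in \cite{CJV15}.

We do not improve the factor $0.678$ for unit-demand agents.
We also do not address XOS valuations, or whether demand oracles allow a factor above $1-1/e$.

\section{Preliminaries}

\subsection{Multilinear Extension}

For $x\in[0,1]^m$, let $R_x$ be the random set that contains each item $j$ independently with probability $x_j$.
The \emph{multilinear extension} of a valuation $v$ is $F(x)=\E[v(R_x)]$.
Its partial derivative is
\begin{align}
\label{eq:derivative}
\partial_jF(x)=\E[v(R_x\cup\{j\})-v(R_x\setminus\{j\})].
\end{align}
It lies in $[0,v([m])]$ and does not depend on $x_j$.
By submodularity, it is nonincreasing in $x$.
We use the following standard consequences.

\begin{lemma}
\label{lem:concave}
Let $x\le x'$ be points of $[0,1]^m$.
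\begin{enumerate}
\item[(a)] $F(x')-F(x)\le\sum_j(x'_j-x_j)\,\partial_jF(x)$.
\item[(b)] $v(O)\le F(x)+\sum_{j\in O}\partial_jF(x)$ for every $O\subseteq[m]$.
\item[(c)] If $z\ge0$ and $x'+z\in[0,1]^m$, then $F(x'+z)-F(x+z)\le F(x')-F(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a) and (c), integrate the gradient in the direction $x'-x$, and use that it is nonincreasing.
For (b), raise the coordinates in $O$ to one, and apply monotonicity and (a).
\end{proof}

\subsection{Notation}

We write $(a)_+=\max\{a,0\}$, and we denote by $F_t=F_{t,\theta_t}$ the multilinear extension of $v_t$.
Let $\Gamma=\sum_t\E[v_t([m])]$.
Giving all the items to one fixed agent is an online policy, so
\begin{align}
\label{eq:gamma}
\Gamma\le T\cdot\OPT .
\end{align}

The average of $N$ independent samples in $[0,s]$ differs from its mean by at most $s/(2\sqrt N)$ in expectation.
The \emph{estimate} of $\partial_jF_t(x)$ is the average of $N$ fresh samples of the quantity in \eqref{eq:derivative}.
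A coin flip with rational bias counts as one step.

The \emph{history} $\Hist_t$ consists of $\theta_1,\dots,\theta_t$, the random bits used in preprocessing, and the random bits used for agents $1,\dots,t$.
The thresholds used for rounding in Lemma~\ref{lem:rounding} are not part of it.

\section{Continuous Extension of Online Policies}
\label{sec:extension}

\subsection{Flows on the Scenario Tree}

The nodes of the \emph{scenario tree} are the possible sequences $(\theta_1,\dots,\theta_t)$, ordered by the prefix relation.
Fix a deterministic policy and an item.
The non-root nodes after which the item is still unassigned form an ideal of this order.
Conversely, an ideal tells us to assign the item when the history first leaves the ideal.
Hence deterministic policies are the ideals of $m$ disjoint copies of the tree without its root, and they form a distributive lattice.

A \emph{fractional policy} is a sequence of random vectors $x_t\in[0,1]^m$ such that $x_t$ is determined by $\Hist_t$ and
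\[
\sum_t x_{tj}\le 1\qquad(j\in[m])
\]
always holds.
It sends one unit of each item into the root; each node consumes a part and passes the rest on.
Its value under the multilinear extension is $\sum_t\E[F_t(x_t)]$.

\begin{lemma}
\label{lem:rounding}
A fractional policy can be rounded online to a policy of welfare $\sum_t\E[F_t(x_t)]$.
In particular, this value is at most $\OPT$.
\end{lemma}
\begin{proof}
Draw thresholds $\xi_1,\dots,\xi_m$ uniformly from $(0,1]$, independently of each other and of everything else.
Give item $j$ to agent $t$ if $\sum_{s<t}x_{sj}<\xi_j\le\sum_{s\le t}x_{sj}$.
The resulting sets are disjoint.
Given $\Hist_T$, the set of agent $t$ is distributed as $R_{x_t}$.
Finally, a randomized policy is a mixture of deterministic ones, so its welfare is at most $\OPT$.
\end{proof}

\subsection{Truncation}

Our motion may consume too much of an item on some branches.
We repair this by serving the agents in order until the capacity runs out.

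\begin{lemma}
\label{lem:truncation}
Let $c\in(0,1]$, and let $b_t\in[0,1-c]^m$ and $z_t\in[0,c]^m$ be determined by $\Hist_t$.
Define $\tilde z_{tj}=\min\{z_{tj},\,c-\sum_{s<t}\tilde z_{sj}\}$.
Then $\tilde z_t$ is determined by $\Hist_t$, and
\begin{gather*}
\sum_t\tilde z_{tj}\le c,\qquad \sum_t(z_{tj}-\tilde z_{tj})=\Bigl(\sum_tz_{tj}-c\Bigr)_+,\\
F_t(b_t+z_t)-F_t(b_t+\tilde z_t)\le\sum_j(z_{tj}-\tilde z_{tj})\,\partial_jF_t(b_t).
\end{gather*}
\end{lemma}
\begin{proof}
By induction on $t$, we have $\sum_{s\le t}\tilde z_{sj}=\min\{c,\sum_{s\le t}z_{sj}\}$.
This gives the first line.
The second line follows from Lemma~\ref{lem:concave}(a) and $\partial_jF_t(b_t+\tilde z_t)\le\partial_jF_t(b_t)$.
\end{proof}

\section{Continuous Greedy Algorithm over Scenario Tree}
\label{sec:greedy}

\subsection{Algorithm and Guarantee}

The algorithm takes a capacity $c\in(0,1]$, a number of phases $K$, and a sample size $N$.
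It also takes starting vectors $b_t\in[0,1-c]^m$, where $b_t$ is determined by $\theta_t$ and the preprocessing.
Put
\[
\delta=c/K,\qquad w_l=(1+\delta)^{l-K}\quad(l=0,\dots,K).
\]
Since $\ln(1+\delta)\ge\delta-\delta^2/2$ and $e^{-s}$ is $1$-Lipschitz on $\R_+$, we have
\begin{align}
\label{eq:w0}
w_0\le 1/e+(1-c)+1/(2K).
\end{align}

\paragraph{Overview of the algorithm}
In phase $l$, agent $t$ examines the items one by one.
She takes a further amount $\delta$ of item $j$ if its weighted marginal value is at least its price, unless the item is blocked.
We record this decision by $y^l_{tj}\in\{0,1\}$.
The \emph{load} of item $j$ in phase $l$ and its average over the phases are
\[
L^l_j=\sum_ty^l_{tj},\qquad \bar L_j=\frac1K\sum_lL^l_j .
\]
The phases consume $c\bar L_j$ of item $j$ in total, so we would like $\bar L_j\le1$.

Two rules are specified in Sections~\ref{sec:independent} and~\ref{sec:correlated}.
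The \emph{blocking rule} decides whether $j$ is blocked for agent $t$ in phase $l$.
It may use the current derivative estimate and the data of the earlier agents in the same phase.
The \emph{multiplier rule} computes a bounded number $\lambda^l_j\ge0$ from the preprocessing, all $T$ types, and the loads $L^1_j,\dots,L^{l-1}_j$.
The multiplier depends on the future, so agent $t$ uses the \emph{price}
\begin{align}
\label{eq:price}
\pi^l_{tj}=\E[\lambda^l_j\mid\Hist_t].
\end{align}

\begin{algorithm}[ht]
\caption{Continuous greedy algorithm on the arrival of agent $t$}
\label{alg:greedy}
\begin{algorithmic}[1]
\State $x\gets b_t$.
\For{$l=1,\dots,K$}
\State Compute estimates $\hat\pi^l_{tj}$ of the prices $\pi^l_{tj}$ (Section~\ref{sec:simulation}).
\For{$j=1,\dots,m$}
\State Let $g^l_{tj}=\partial_jF_t(x)$, and compute its estimate $\hat g^l_{tj}$.
\State Set $y^l_{tj}=1$ if $j$ is not blocked and $w_{l-1}\hat g^l_{tj}\ge\hat\pi^l_{tj}$; otherwise set $y^l_{tj}=0$.
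\State $x_j\gets x_j+\delta y^l_{tj}$.
\EndFor
\EndFor
\State \Return $x_t=x$.
\end{algorithmic}
\end{algorithm}

Each pair $(t,l)$ uses its own independent string of random bits.
The definition is not circular.
Indeed, suppose that phases $1,\dots,l-1$ have been defined for all the agents.
They determine $\lambda^l_j$ as a function of the types, the preprocessing, and the strings of those phases.
The strings of the other phases are independent of these data, so they do not affect \eqref{eq:price}.
Hence $\pi^l_{tj}$ depends only on information that is available when agent $t$ starts phase $l$.
This defines phase $l$ for agents $1,\dots,T$ in turn.

Let $D^l_j$ be the largest $g^l_{tj}$ over the agents $t$ for whom $j$ is blocked in phase $l$, and let $D^l_j=0$ if there is no such agent.
We collect the sampling errors in
\[
r^l_{tj}=|\hat g^l_{tj}-g^l_{tj}|+|\hat\pi^l_{tj}-\pi^l_{tj}|,\qquad
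\Err=\delta\sum_{l,t,j}\E[r^l_{tj}].
\]

\begin{theorem}
\label{thm:greedy}
For any blocking rule and multiplier rule, the value $V=\sum_t\E[F_t(x_t)]$ of the output of Algorithm~\ref{alg:greedy} satisfies
\[
V\ge(1-w_0)\OPT+\delta\sum_{j,l}\E\bigl[\lambda^l_j(L^l_j-1)-D^l_j\bigr]-\Err .
\]
\end{theorem}

The proof uses the following conservation law.
It says that paying prices at the nodes is the same as paying multipliers on the branches.

\begin{lemma}
\label{lem:conservation}
If $a_t$ is bounded and determined by $\Hist_t$ for each $t$, then
$\E[\sum_t\pi^l_{tj}a_t]=\E[\lambda^l_j\sum_ta_t]$.
\end{lemma}
\begin{proof}
For each $t$, we have $\pi^l_{tj}a_t=\E[\lambda^l_ja_t\mid\Hist_t]$.
Take expectations and sum over $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Fix an optimal deterministic policy.
Let $O_t$ be the set that it gives to agent $t$, and let $o_{tj}$ be the indicator of $j\in O_t$.
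Then $o_{tj}$ is determined by $\Hist_t$, and $\sum_to_{tj}\le1$.

Let $x^l_t$ be the vector of agent $t$ after phase $l$, with $x^0_t=b_t$.
Since $F_t$ is affine in each coordinate,
\begin{align}
\label{eq:gain}
F_t(x^l_t)-F_t(x^{l-1}_t)=\delta\sum_jy^l_{tj}g^l_{tj}.
\end{align}
The vector only increases, so $g^l_{tj}\ge\partial_jF_t(x^l_t)$.
Lemma~\ref{lem:concave}(b) therefore gives $F_t(x^l_t)\ge v_t(O_t)-\sum_jo_{tj}g^l_{tj}$.
Using $w_l=(1+\delta)w_{l-1}$, we obtain
\begin{align}
w_lF_t(x^l_t)-w_{l-1}F_t(x^{l-1}_t)
&=\delta w_{l-1}\Bigl(F_t(x^l_t)+\sum_jy^l_{tj}g^l_{tj}\Bigr)\notag\\
&\ge\delta w_{l-1}v_t(O_t)+\delta\sum_j(y^l_{tj}-o_{tj})\,w_{l-1}g^l_{tj}.
\label{eq:phase}
\end{align}

We claim that
\begin{align}
\label{eq:choice}
(y^l_{tj}-o_{tj})\,w_{l-1}g^l_{tj}\ge(y^l_{tj}-o_{tj})\,\pi^l_{tj}-o_{tj}D^l_j-r^l_{tj}.
\end{align}
If $j$ is not blocked, the choice of $y^l_{tj}$ gives $(y^l_{tj}-o_{tj})(w_{l-1}\hat g^l_{tj}-\hat\pi^l_{tj})\ge0$.
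Replacing the estimates by the true values changes this product by at most $r^l_{tj}$, because $w_{l-1}\le1$.
If $j$ is blocked, then $y^l_{tj}=0$, $w_{l-1}g^l_{tj}\le D^l_j$, and $\pi^l_{tj}\ge0$.
Thus \eqref{eq:choice} holds in both cases.

Lemma~\ref{lem:conservation} and $\lambda^l_j\ge0$ give
\[
\E\Bigl[\sum_t(y^l_{tj}-o_{tj})\pi^l_{tj}\Bigr]
=\E\Bigl[\lambda^l_j\Bigl(L^l_j-\sum_to_{tj}\Bigr)\Bigr]\ge\E[\lambda^l_j(L^l_j-1)].
\]
We also have $\sum_to_{tj}D^l_j\le D^l_j$.
Now substitute \eqref{eq:choice} into \eqref{eq:phase}, sum over $l$ and $t$, and take expectations.
The left-hand side telescopes to at most $V$, and $\sum_l\delta w_{l-1}=1-w_0$.
The theorem follows.
\end{proof}

\subsection{Nested Simulation}
\label{sec:simulation}

It remains to estimate the prices.
Rare types may have very large values, so we allow importance sampling.
We call a function $U(\theta_1,\dots,\theta_T)$ an \emph{envelope} if the following conditions hold.
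\begin{itemize}
\item Every multiplier is at most $U$.
\item We can efficiently compute $u_t=\E[U\mid\theta_1,\dots,\theta_t]$.
\item When $u_t>0$, we can efficiently sample the future types from their conditional distribution reweighted by $U/u_t$.
\end{itemize}

If $u_t=0$, the prices at $t$ are zero, and we use this value.
Otherwise, agent $t$ draws one sample for phase $l$ as follows.
She draws future types from the reweighted distribution.
Starting from the recorded data of agents $1,\dots,t$, she runs phases $1,\dots,l-1$ for the simulated agents $t+1,\dots,T$, with fresh random bits.
She then evaluates $\lambda^l_j$ and outputs $u_t\lambda^l_j/U$ for each $j$.
The estimate $\hat\pi^l_{tj}$ is the average of $N$ independent samples.

\begin{lemma}
\label{lem:simulation}
With these estimates,
\[
\Err\le\frac{m(\Gamma+T\,\E[U])}{2\sqrt N}.
\]
The total running time is at most $(2TN)^K\tau$, where $\tau$ bounds the work per sample outside the recursive calls.
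\end{lemma}
\begin{proof}
Given the recorded data and all the types, the simulated phases have the same distribution as the real ones.
The factor $u_t/U$ cancels the reweighting, and $\lambda^l_j=0$ whenever $U=0$.
Hence each sample has mean $\pi^l_{tj}$ and lies in $[0,u_t]$.
It follows that $\E[r^l_{tj}]\le(\E[v_t([m])]+\E[U])/(2\sqrt N)$.
Summing and using $\delta K\le1$ gives the first claim.

Let $\tau_l$ bound the time needed to run the first $l$ phases for all the agents, with $\tau_0=0$.
Then $\tau_l\le\tau_{l-1}+TN(\tau_{l-1}+\tau)$.
Therefore $\tau_K+\tau\le(1+TN)^K\tau$.
\end{proof}

\section{Independent Valuations}
\label{sec:independent}

In this section we prove Theorem~\ref{thm:main}.
We may assume that $1/\epsilon$ is an integer and that $\epsilon\le1/4$.
We set
\[
c=1-\epsilon,\qquad W=\epsilon^{-3},\qquad K=W^4,\qquad N=(3mT^2/\epsilon)^2 .
\]

\paragraph{Overview of the algorithm}
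Overusing an item costs at most its largest marginal value over the agents.
At the zero vector, the sum of these largest values can be far greater than $\OPT$; a single unit-demand agent already shows this.
We therefore start from a preliminary allocation that uses only an $\epsilon$-fraction of each item and makes the sum $O(\OPT/\epsilon^2)$.
We then run Algorithm~\ref{alg:greedy}, truncate, and round.

\subsection{Preliminary Allocation}

Let $p_{t,\theta}$ be the probability that agent $t$ has type $\theta$.
Algorithm~\ref{alg:reserve} is run once, before any agent arrives.
The prefix in step~4 exists because the probabilities sum to $T\ge1$.
Its total probability is less than $2$.

\begin{algorithm}[ht]
\caption{Preliminary allocation}
\label{alg:reserve}
\begin{algorithmic}[1]
\State $b_{t,\theta}\gets0\in\R^m$ for every pair $(t,\theta)$.
\For{$j=1,\dots,m$}
\State For every pair, let $h_{t,\theta,j}=\partial_jF_{t,\theta}(b_{t,\theta})$, and compute its estimate $\hat h_{t,\theta,j}$.
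\State Sort the pairs by decreasing $\hat h_{t,\theta,j}$. Let $Q_j$ be the shortest prefix with $\sum_{Q_j}p_{t,\theta}\ge1$.
\State Set the $j$-th coordinate of $b_{t,\theta}$ to $\epsilon^2$ for all $(t,\theta)\in Q_j$.
\EndFor
\end{algorithmic}
\end{algorithm}

We write $b_t$, $h_{tj}$, and $\hat h_{tj}$ for these quantities at the realized type $\theta_t$.
Define
\[
P_j=\max_t\hat h_{tj},\qquad \rho_j=\sum_t|\hat h_{tj}-h_{tj}|,\qquad
\Err_0=\sum_j\E[\rho_j]\le\frac{m\Gamma}{2\sqrt N}.
\]
Derivatives are nonincreasing, so for every $x\ge b_t$,
\begin{align}
\label{eq:derivative-bound}
\partial_jF_t(x)\le h_{tj}\le P_j+|\hat h_{tj}-h_{tj}|.
\end{align}

To respect the reserved capacity, put $\tilde b_{tj}=0$ if at least $1/\epsilon$ agents $s<t$ have $b_{sj}>0$, and put $\tilde b_{tj}=b_{tj}$ otherwise.
Then $\sum_t\tilde b_{tj}\le\epsilon$.

\begin{lemma}
\label{lem:reserve}
The preliminary allocation satisfies
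\[
\sum_t\E[F_t(b_t)-F_t(\tilde b_t)]\le4\epsilon\,\OPT,\qquad
\sum_j\E[P_j]\le\frac{4\,\OPT}{\epsilon^2}+2\Err_0 .
\]
\end{lemma}
\begin{proof}
We fix the random bits of Algorithm~\ref{alg:reserve}, and average over them at the end.
Let $B=\sum_t\E[F_t(b_t)]$.
Raising the coordinates in the order $1,\dots,m$ gives
\begin{align}
\label{eq:telescope}
F_t(b_t)=\sum_jb_{tj}h_{tj},\qquad F_t(\tilde b_t)\ge\sum_j\tilde b_{tj}h_{tj},
\end{align}
where the inequality holds because $\tilde b_t\le b_t$ and derivatives are nonincreasing.

The number of agents $s<t$ with $b_{sj}>0$ has mean less than $2$, and it is independent of $\theta_t$.
By Markov's inequality, given $\theta_t$, we have $\tilde b_{tj}\ne b_{tj}$ with probability at most $2\epsilon$.
Hence \eqref{eq:telescope} yields $\sum_t\E[F_t(\tilde b_t)]\ge(1-2\epsilon)B$.
Since $(\tilde b_t)$ is a fractional policy, Lemma~\ref{lem:rounding} gives $B\le\OPT/(1-2\epsilon)\le2\,\OPT$.
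This proves the first inequality.

Let $\gamma_j$ be the smallest estimate in $Q_j$.
Every pair outside $Q_j$ has estimate at most $\gamma_j$, and $Q_j$ has total probability at least one.
Therefore
\[
\E[P_j]\le\gamma_j+\sum_{Q_j}p_{t,\theta}\hat h_{t,\theta,j}
\le2\sum_{Q_j}p_{t,\theta}\hat h_{t,\theta,j}
\le2\sum_{Q_j}p_{t,\theta}h_{t,\theta,j}+2\E[\rho_j].
\]
By \eqref{eq:telescope}, we have $\sum_j\sum_{Q_j}p_{t,\theta}h_{t,\theta,j}=B/\epsilon^2$.
Summing over $j$ proves the second inequality.
\end{proof}

\subsection{Multipliers}

We run Algorithm~\ref{alg:greedy} from the vectors $b_t$, with the following rules.
\begin{itemize}
\item Item $j$ is blocked for agent $t$ in phase $l$ if $\sum_{s<t}y^l_{sj}=W$. Thus $L^l_j\le W$.
\item The multiplier is $\lambda^l_j=2P_j\mu^l_j$. Here $\mu^1_j=0$, and $\mu^{l+1}_j$ is the point of $[0,1]$ nearest to $\mu^l_j+\eta(L^l_j-1)$, where $\eta=W^{-3}$.
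\end{itemize}

The function $U=2\sum_sv_s([m])$ is an envelope, and $\E[U]=2\Gamma$.
Indeed, $2P_j\le U$, and
\[
u_t=2\sum_{s\le t}v_s([m])+2\sum_{s>t}\E[v_s([m])].
\]
The reweighted future is the following mixture.
With probability $2\sum_{s\le t}v_s([m])/u_t$, draw the future types from the prior.
For each $s>t$, with probability $2\E[v_s([m])]/u_t$, draw $\theta_s$ with probability proportional to $p_{s,\theta}\,v_{s,\theta}([m])$, and draw the other future types from the prior.

\begin{lemma}
\label{lem:gradient}
For every item $j$ and every outcome,
\[
\delta\sum_l\bigl(\lambda^l_j(L^l_j-1)-D^l_j\bigr)\ge cP_j(\bar L_j-1)_+-\frac{3P_j}{W}-\rho_j .
\]
\end{lemma}
\begin{proof}
We omit the subscript $j$.
Let $\mu^*=1$ if $\bar L>1$, and let $\mu^*=0$ otherwise.
Projection onto $[0,1]$ does not increase the distance to $\mu^*$, and $|L^l-1|\le W$.
Hence
\[
(\mu^{l+1}-\mu^*)^2\le(\mu^l-\mu^*)^2+2\eta(\mu^l-\mu^*)(L^l-1)+\eta^2W^2 .
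\]
Summing over $l$ gives
\[
\sum_l(\mu^*-\mu^l)(L^l-1)\le\frac1{2\eta}+\frac{\eta KW^2}{2}=\frac KW .
\]
Multiplying by $2P\delta$, we obtain
\[
\delta\sum_l\lambda^l(L^l-1)\ge2cP\bigl((\bar L-1)_+-1/W\bigr).
\]

Next, $D^l\le P+\rho$ by \eqref{eq:derivative-bound}, and $D^l=0$ unless $L^l=W$.
At most $K\bar L/W$ phases have $L^l=W$.
Therefore
\[
\delta\sum_lD^l\le cP\bar L/W+\rho\le cP\bigl((\bar L-1)_++1/W\bigr)+\rho .
\]
Subtracting this from the previous inequality, and using $c\le1$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z_t=x_t-b_t$, and let $\tilde z_t$ be its truncation from Lemma~\ref{lem:truncation}.
The vectors $\tilde b_t+\tilde z_t$ use at most $\epsilon+c=1$ of each item, so they form a fractional policy.
We round it by Lemma~\ref{lem:rounding}, and we denote the resulting welfare by $\ALG$.

Since $\sum_tz_{tj}=c\bar L_j$ and $z_{tj}\le1$, Lemma~\ref{lem:truncation} and \eqref{eq:derivative-bound} give
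\[
\sum_t\bigl(F_t(x_t)-F_t(b_t+\tilde z_t)\bigr)\le\sum_j\bigl(cP_j(\bar L_j-1)_++\rho_j\bigr).
\]
We combine this with Theorem~\ref{thm:greedy} and Lemma~\ref{lem:gradient}.
The terms containing $(\bar L_j-1)_+$ cancel, and we get
\[
\sum_t\E[F_t(b_t+\tilde z_t)]\ge(1-w_0)\OPT-\frac3W\sum_j\E[P_j]-2\Err_0-\Err .
\]
By Lemma~\ref{lem:reserve}, we have $(3/W)\sum_j\E[P_j]\le12\epsilon\,\OPT+\Err_0$.
By Lemma~\ref{lem:concave}(c) and Lemma~\ref{lem:reserve}, replacing $b_t$ by $\tilde b_t$ loses at most $4\epsilon\,\OPT$.
By Lemma~\ref{lem:simulation} and \eqref{eq:gamma},
\[
3\Err_0+\Err\le3mT\Gamma/\sqrt N\le\epsilon\,\OPT .
\]
Finally, \eqref{eq:w0} gives $w_0\le1/e+2\epsilon$.
Altogether,
\[
\ALG\ge(1-1/e-19\epsilon)\OPT .
\]

The sample size $N$, the time for Algorithm~\ref{alg:reserve}, and the work per sample are polynomial in the input size and $1/\epsilon$.
Since $K=\epsilon^{-12}$, Lemma~\ref{lem:simulation} gives the claimed running time.
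Rescaling $\epsilon$ completes the proof.
\end{proof}

\section{Correlated Valuations}
\label{sec:correlated}

In this section we prove Theorem~\ref{thm:correlated}.
Lemma~\ref{lem:reserve} relied on independence, so we now take $b_t=0$ and $c=1$.
We may assume that $\epsilon\le1/4$ and that $\epsilon$ and $\zeta$ are reciprocals of integers.
We set
\[
\sigma=\frac{\zeta}{6m},\qquad
W=1+\Bigl\lceil\log_{1+\epsilon}\frac1\sigma\Bigr\rceil,\qquad
\eta=\frac{\epsilon}{2W^2},\qquad
K=\Bigl\lceil\frac{4}{\epsilon\eta}\ln\frac{8W}{\epsilon\sigma}\Bigr\rceil .
\]

\paragraph{Overview of the algorithm}
We change both rules so that their errors are proportional to the value collected.
An item is blocked only for an agent who values it much less than the earlier takers of the same phase did in total.
The multipliers change geometrically.
The precise rules are as follows.
\begin{itemize}
\item Item $j$ is blocked for agent $t$ in phase $l$ if $\hat g^l_{tj}<\sigma+\epsilon\sum_{s<t}y^l_{sj}\hat g^l_{sj}$.
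\item The multipliers are $\lambda^1_j=\sigma$ and $\lambda^{l+1}_j=\lambda^l_j\bigl(1+\eta(L^l_j-1+\epsilon)\bigr)$.
\end{itemize}

Each time the item is taken, the blocking threshold grows by a factor of at least $1+\epsilon$.
No estimate exceeds one, so $L^l_j\le W$.
Hence $|L^l_j-1+\epsilon|\le W$.
Since $\eta W\le1/2$, the multipliers are positive, and the constant $U=\sigma(1+\eta W)^K$ is an envelope.
For a constant envelope, the conditional sampler is all that is needed.
We take $N=\lceil(3mT(1+U)/\zeta)^2\rceil$.
Then Lemma~\ref{lem:simulation} and $\Gamma\le T$ give $\Err\le\zeta/6$.

\begin{lemma}
\label{lem:multiplicative}
For every item $j$ and every outcome,
\[
\delta\sum_l\lambda^l_j(L^l_j-1)\ge2(\bar L_j-1)_+-2\sigma-2\epsilon\delta\sum_l\lambda^l_jL^l_j .
\]
\end{lemma}
\begin{proof}
We omit the subscript $j$, and recall that $\delta=1/K$.
The update rule telescopes to
\[
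\Delta:=\delta\sum_l\lambda^l(L^l-1+\epsilon)=\frac{\lambda^{K+1}-\sigma}{\eta K}.
\]
Since $\eta K\ge1$, we have $\Delta\ge-\sigma$.

Suppose that $\bar L>1$.
Using $\ln(1+s)\ge s-s^2$ for $|s|\le1/2$, we get
\[
\ln(\lambda^{K+1}/\sigma)\ge\eta K\epsilon-\eta^2KW^2=\eta K\epsilon/2 .
\]
By the choice of $K$,
\[
e^{\eta K\epsilon/2}\ge\frac{\eta K\epsilon}{4}\,e^{\eta K\epsilon/4}\ge\frac{2W\eta K}{\sigma}.
\]
Thus $\Delta\ge2W-\sigma$ in this case.
Since $\bar L\le W$, in both cases we have $\Delta\ge2(\bar L-1)_+-\sigma$.

The lemma now follows from the identity
\[
\delta\sum_l\lambda^l(L^l-1)=\frac{1}{1-\epsilon}\Bigl(\Delta-\epsilon\delta\sum_l\lambda^lL^l\Bigr)
\]
and from $1\le1/(1-\epsilon)\le2$.
\end{proof}

\begin{lemma}
\label{lem:relative}
The following inequalities hold:
\[
\delta\sum_{j,l}\E[\lambda^l_jL^l_j]\le V+\Err,\qquad
\delta\sum_{j,l}\E[D^l_j]\le m\sigma+\epsilon V+\Err .
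\]
\end{lemma}
\begin{proof}
Since $b_t=0$, equation \eqref{eq:gain} gives $V=\delta\sum_{l,t,j}\E[y^l_{tj}g^l_{tj}]$.
If $y^l_{tj}=1$, then $\hat\pi^l_{tj}\le\hat g^l_{tj}$, and so $\pi^l_{tj}\le g^l_{tj}+r^l_{tj}$.
Lemma~\ref{lem:conservation} with $a_t=y^l_{tj}$ now gives the first inequality.

If $j$ is blocked for agent $t$ in phase $l$, then
\[
g^l_{tj}\le r^l_{tj}+\sigma+\epsilon\sum_{s<t}y^l_{sj}(g^l_{sj}+r^l_{sj}).
\]
Hence $D^l_j\le\sigma+\epsilon\sum_sy^l_{sj}g^l_{sj}+\sum_sr^l_{sj}$.
Summing over $j$ and $l$ gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:correlated}]
We truncate the vectors $x_t$ by Lemma~\ref{lem:truncation}, and round the result by Lemma~\ref{lem:rounding}.
Let $Y=\sum_j\E[(\bar L_j-1)_+]$.
Every derivative is at most one, so the welfare satisfies $\ALG\ge V-Y$.

Substituting Lemmas~\ref{lem:multiplicative} and~\ref{lem:relative} into Theorem~\ref{thm:greedy} yields
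\[
V\ge(1-w_0)\OPT+2Y-3m\sigma-3\epsilon V-3\Err .
\]
We have $3m\sigma+3\Err\le\zeta$ and $1+3\epsilon\le2$.
Therefore
\[
(1+3\epsilon)(V-Y)\ge(1-w_0)\OPT-\zeta .
\]
By \eqref{eq:w0}, we have $w_0\le1/e+\epsilon$.
Hence $\ALG\ge(1-1/e-4\epsilon)\OPT-\zeta$.

The quantities $W$, $K$, and $\ln(1+U)$ are bounded by polynomials in $1/\epsilon$ and $\log(1/\sigma)$.
Thus $K\log(2TN)$ is bounded by a polynomial in $1/\epsilon$ and $\log(mT/\zeta)$, and Lemma~\ref{lem:simulation} gives the claimed running time.
Rescaling $\epsilon$ completes the proof.
\end{proof}

\end{document}
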